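\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GUE}{\mathrm{GUE}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Fluctuations at the cusps and edges of the spectrum\\ of full rank deformed band matrices}
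\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hermitian random matrices of size $N=nW$ made of $n\times n$ blocks, with an arbitrary stochastic variance profile between the blocks and the same deterministic matrix added to each diagonal block. Their density of states is a free convolution, which may have inner edges and cusps. We prove that the local eigenvalue statistics at such a point are those of the deformed GUE under one condition on the profile: its hitting times must be smaller than $N\rho^2$ by a power of $N$, where $1/(N\rho)$ is the local spacing. For band matrices this gives the Pearcey process when $W\ge N^{3/4+\delta}$ in dimension one, and when $W\ge N^{1/2+\delta}$ in every dimension $d\ge2$. The exponent $1/2$ is optimal. We also obtain Tracy--Widom fluctuations at inner and outer edges, equidistribution of the eigenvectors over the blocks, and an extension to non Gaussian entries.
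\end{abstract}

\section{Introduction and results}
\subsection{Motivations}

Three kinds of local statistics typically occur in the spectrum of a large Hermitian random matrix. The sine process appears in the bulk, the Airy process at a square root edge \cite{TW1}, and the Pearcey process at a \emph{cusp}, where two components of the spectrum touch \cite{BH,TW2}. The simplest model displaying all three is the deformed GUE, the sum of a GUE matrix and a deterministic matrix of full rank. Its eigenvalues are determinantal \cite{BH,Joh}. After the work \cite{Shc} on edges, Capitaine and P\'ech\'e \cite{CP} derived Airy and Pearcey asymptotics for general deformations by centering the eigenvalues with a finite $N$ free convolution. A version with weaker assumptions is in \cite{NV}.

\paragraph{}These limits do not depend on the distribution of the entries. This is proved in \cite{LS,KY,AEKS} at edges and in \cite{EKS,CEKS,EHR} at cusps, even for correlated entries. All these models are of \emph{mean field} type: the variances of the entries are of order $1/N$. At a cusp this is used in an essential way. The proofs compare the matrix with one that contains a small independent GUE or GOE component, and no such component exists when most entries are forced to vanish.

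\paragraph{}The main examples beyond mean field are band matrices, whose entries vanish away from the diagonal of a $d$-dimensional lattice. Let $W$ be the order of the number of nonzero entries in a row. The Thouless criterion predicts mean field statistics when the random walk defined by the variances explores the lattice fast enough. In the bulk this has been proved for $W\gg N^{1/2}$ if $d=1$ \cite{YY,ER} and for $W\ge N^\delta$ if $d\ge2$ \cite{DYYY2,DYYY3}. At the edges of the semicircle, Sodin \cite{Sod} found the threshold $N^{5/6}$ for $d=1$, and Liu and Zou \cite{LZ1} treated higher dimensions, with threshold $N^{2/3}$ for $d=2$. Edge eigenvectors are studied in \cite{YaY}; see also \cite{TYY} for block Schr\"odinger operators. For an arbitrary stochastic profile, Liu and Zou \cite{LZ2} obtained the Tracy--Widom law under a mixing condition at a time $o(N^{1/3})$. Their moment method is built on the semicircle law and allows deformations of finite rank. To our knowledge, the third universality class has not been established for any band matrix.

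\paragraph{}We prove it here. We compare a full rank deformation of a block matrix with an arbitrary profile directly with the deformed GUE. A single criterion covers edges, cusps, and the small gaps and nearly vanishing minima that interpolate between them.

\subsection{Model and results}

Split $\{1,\dots,N\}$ into $n$ blocks of $W$ indices, and let $P_a$ be the projection on block $a$. We consider
$$H=I_n\otimes A+X$$
under the following assumptions. Everything may depend on $N$ except the positive constants $c_0,C_0,\delta$.
\begin{itemize}
\item[$(H_1)$] $S$ is a symmetric irreducible stochastic $n\times n$ matrix. The matrix $X$ is Hermitian, with independent centered Gaussian entries on and above the diagonal, real on the diagonal and circular complex above it. For $x$ in block $a$ and $y$ in block $b$,
$$\E|X_{xy}|^2=v_{xy}:=S_{ab}/W .$$
\item[$(H_2)$] $A$ is a deterministic Hermitian $W\times W$ matrix with $\|A\|_\op\le C_0$ and empirical spectral measure $\nu$. A real number $\omega_0$ is given, at distance at least $c_0$ from the spectrum of $A$. Define $m_k$, $\gamma$ and $\rho>0$ by
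$$m_k=\int\frac{d\nu(x)}{(x-\omega_0)^k},\qquad \gamma=|m_3|,\qquad N\rho^3(\gamma+\rho)=1 .$$
We assume $|m_2-1|\le C_0/(N\rho^2)$, and we set $E_0=\omega_0-m_1$ and $\eta=1/(N\rho)$.
\item[$(H_3)$] Let $J$ be the $n\times n$ matrix with all entries $1/n$. Then
$$T:=n\max_a\,\big[(I-S+J)^{-1}\big]_{aa}\le N^{-\delta}\,N\rho^2 .$$
\end{itemize}
When $S=J$, the matrix $H$ is a deformed GUE, which we denote by $H^{\GUE}$.

By \cite{Bia}, the edges and cusps of the free convolution $\mu_{sc}\boxplus\nu$ are the points $\omega_0-m_1$ for which $m_2=1$. The separation of $\omega_0$ from the spectrum of $A$ is the usual regularity assumption, also in force in \cite{CP}. The number $\eta$ is the eigenvalue spacing at $E_0$. At a cusp $\gamma=0$ and $\rho=N^{-1/4}$, while at a regular edge $\gamma$ is of order $1$ and $\rho$ is of order $N^{-1/3}$.

The number $T-1$ is the largest mean hitting time of a site for the walk $S$ started from the uniform law. Thus $(H_3)$ asks that hitting times be below $N^{1/2-\delta}$ at a cusp, and at most of order $N^{1/3-\delta}$ at a regular edge. In the latter case it is close in spirit to the condition of \cite{LZ2}.

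We write $\lambda_i$ for the eigenvalues of $H$ and $u_i$ for orthonormal eigenvectors. Our main result is the following comparison.

\begin{theorem}\label{thm:main}
Assume $(H_1)$--$(H_3)$. Let $\phi\in C_c^\infty(\R)$ be real, let $\Phi$ be smooth with derivatives of polynomial growth, and set $F(H)=\Phi\big(\sum_i\phi((\lambda_i-E_0)/\eta)\big)$. For all $\varepsilon,C>0$ and all large $N$,
\begin{equation}\label{main1}
\big|\E F(H)-\E F(H^{\GUE})\big|\le N^\varepsilon\,\frac{T}{N\rho^2},
\end{equation}
\begin{equation}\label{main2}
\E\sum_{i:\,|\lambda_i-E_0|\le C\eta}\ \frac1n\sum_{a=1}^n\big(n\|P_au_i\|^2-1\big)^2\le N^\varepsilon\Big(\frac{T}{N\rho^2}\Big)^2 .
\end{equation}
\end{theorem}

We next specialize to a cusp, as occurs at $E_0=0$ when $\nu=(\delta_1+\delta_{-1})/2$. The Pearcey process is the determinantal process with kernel
$$K_P(x,y)=\frac1{(2\pi i)^2}\int_{i\R}d\zeta\int_\Gamma dw\ \frac{e^{-\zeta^4/4-y\zeta+w^4/4+xw}}{\zeta-w},$$
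where $\Gamma$ consists of the rays from $\pm\infty e^{i\pi/4}$ to $0$ and from $0$ to $\pm\infty e^{-i\pi/4}$.

\begin{theorem}\label{thm:P}
Assume $(H_1)$ and $(H_2)$ with $m_2=1$ and $m_3=0$. Set $x_i=m_4^{-1/4}N^{3/4}(\lambda_i-E_0)$.
\begin{itemize}
\item[(i)] If $T\le N^{1/2-\delta}$, then $\sum_i\delta_{x_i}$ converges in law to the Pearcey process. Moreover, for every continuous $f:\R^k\to\R$ with compact support,
$$\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f(x_{i_1},\dots,x_{i_k})\longrightarrow\int_{\R^k}f(y)\det\big(K_P(y_i,y_j)\big)_{i,j=1}^k\,dy .$$
\item[(ii)] If $N^{-1/2}\,n\min_aS_{aa}\to\infty$, then $\sum_i\delta_{x_i}$ does not converge to the Pearcey process, even along a subsequence and with $E_0$ replaced by any deterministic centering.
\end{itemize}
\end{theorem}

We now turn to regular edges. We state the result for the right endpoint of any component of the spectrum; left endpoints follow by changing $A$ into $-A$.

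\begin{theorem}\label{thm:A}
Assume $(H_1)$--$(H_3)$ with $m_2=1$ and $m_3\le-c_0$. There is $c>0$ with the following property. If $\lambda_{(1)}\ge\lambda_{(2)}\ge\cdots$ are the eigenvalues of $H$ below $E_0+c$, then for every fixed $k$ the vector
$$\gamma^{-1/3}N^{2/3}\big(\lambda_{(1)}-E_0,\dots,\lambda_{(k)}-E_0\big)$$
converges in law to the $k$ largest points of the Airy process.
\end{theorem}

\begin{remark}
For a band matrix the blocks are indexed by a $d$-dimensional discrete torus, and $S_{ab}=1/(2d+1)$ when $a$ and $b$ are equal or adjacent. Then $T$ is of order $n^2$, $n\log n$ or $n$, according as $d=1$, $d=2$ or $d\ge3$. After a change of $\delta$, assumption $(H_3)$ reads as follows.
$$\begin{array}{c|cc}
&\text{cusp}&\text{regular edge}\\ \hline
d=1&W\ge N^{3/4+\delta}&W\ge N^{5/6+\delta}\\
d\ge2&W\ge N^{1/2+\delta}&W\ge N^{2/3+\delta}
\end{array}$$
By Theorem \ref{thm:P}(ii), the cusp exponent is optimal for every $d\ge2$. For $d=1$, the exponent $3/4$ is the one predicted by the Thouless criterion, but we do not prove that it is necessary. The edge exponents for $d=1,2$ are the thresholds found in \cite{Sod,LZ1} without deformation. For $d\ge3$ and $A=0$, narrower bands are treated in \cite{LZ1}.
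\end{remark}

Finally, the entries need not be Gaussian. Let $\widetilde H=I_n\otimes A+\widetilde X$, where $\widetilde X$ is Hermitian with independent entries on and above the diagonal, and $\E|\widetilde X_{xy}|^p\le C_pv_{xy}^{p/2}$ for all $p$. We say that $q$ moments match if the joint moments of order at most $q$ of the real and imaginary parts of each entry are the same for $\widetilde X$ and $X$.

\begin{theorem}\label{thm:U}
Assume $(H_1)$--$(H_3)$. Suppose that four moments match, or that three moments match and $n\rho\le N^{-\delta}$. If $\Phi$ and its derivatives are bounded, then $\E F(\widetilde H)-\E F(H^{\GUE})\to0$. In particular, the rescaled eigenvalues of $\widetilde H$ converge in law to the Pearcey process in the setting of Theorem \ref{thm:P}(i), and to the Airy process in that of Theorem \ref{thm:A}.
\end{theorem}

After decreasing $\delta$, the condition $n\rho\le N^{-\delta}$ follows from $(H_3)$ at regular edges and for band matrices with $d=1$.

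\paragraph{}Our starting point is the hierarchy of equations for products of resolvents along a Brownian flow, together with its tree approximation. Both are due to Yau and Yin \cite{YY} and build on the method of characteristics (see \cite{vSW}, and \cite{EHR} for mean field cusps). We add two ingredients. The first is a family of norms in which the hierarchy can be controlled from the hitting time alone, with no spatial decay or translation invariance. These norms take advantage of the smallness of $m_3$ at a cusp. The second is a bound in expectation which is precise enough to interpolate the profile all the way from $S$ to $J$. No Gaussian component has to be extracted.

The paper is arranged as follows. Section \ref{sec:det} contains the deterministic estimates. In Section \ref{sec:loops} we compare products of resolvents with their deterministic equivalents. The four theorems are proved in Section \ref{sec:proofs}.

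\paragraph{Notations.}We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. An event holds with high probability if its complement has probability $O(N^{-D})$ for every $D$. We write $a\prec b$ if, for each $\varepsilon>0$, we have $|a|\le N^\varepsilon b$ with high probability. These bounds are uniform in all deterministic parameters, except the number of resolvents involved, which is fixed.

\section{Free convolution and deterministic equivalents}\label{sec:det}

We assume $(H_1)$--$(H_3)$ in Sections \ref{sec:det} and \ref{sec:loops}, and we fix $\varepsilon_0\in(0,\delta/10)$.

\subsection{Scales and characteristic curves}

For $0<s\le1$, let $r=r(s)\in(0,1]$ solve $r(\gamma+r)=s$, and set
$$\kappa=sr,\qquad V=1+Ts,\qquad R=\frac V{n\kappa},\qquad \Delta=\frac{V^2}{Nsr^2}.$$
The quantity $\Delta$ will be our small parameter. We shall use the identities
\begin{equation}\label{ident}
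\frac{nR^2}W=\frac\Delta s,\qquad \frac{Wr}R=\frac{Nsr^2}V=\frac V\Delta .
\end{equation}
The function $r$ increases with $s$, while $s/r^2$ and $V/s$ do not increase. Hence
\begin{equation}\label{mono}
s/r^2,\quad rR,\quad R,\quad V/r^2,\quad \Delta\qquad\text{are nonincreasing functions of }s .
\end{equation}

For $\Im\omega>0$, put $m(\omega)=\int(x-\omega)^{-1}d\nu(x)$ and $\mu=\int|x-\omega|^{-2}d\nu(x)$. Let $C_1$ be a large constant. We call $\omega$ \emph{admissible} if
$$\Im\omega\ge N^{-2},\qquad|\omega-\omega_0|\le\frac{c_0}2,\qquad\frac12\le\mu<1,\qquad C_1\,r(1-\mu)\ge\max\big(N^{\varepsilon_0}\rho,\,|\omega-\omega_0|\big).$$
For such $\omega$ and $0\le t\le1$, define
$$z_t=\omega-t\,m(\omega),\qquad s_t=1-t\mu,$$
and let $r_t,\kappa_t,V_t,R_t,\Delta_t$ be the above scales at $s=s_t$. Thus $\omega$ is the value at $z_t$ of the subordination function of the free convolution of $\nu$ with a semicircle law of variance $t$. We drop the index $t$ when only one time is involved.

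For large $N$ we have $r_1\ge\rho$, so $s_t\ge\rho(\gamma+\rho)=1/(N\rho^2)\ge N^{-1/2}$. When $r\asymp N^{\varepsilon_0}\rho$, assumption $(H_3)$ gives $V\asymp1$, and $N^{3\varepsilon_0}\lesssim Nsr^2\lesssim N^{4\varepsilon_0}$. With \eqref{mono}, it follows that
\begin{equation}\label{small}
\Im z_t=s_t\Im\omega\ge N^{-3},\qquad\int_0^1\frac{du}{s_u}\lesssim\log N,\qquad\Delta_t\lesssim N^{-3\varepsilon_0}.
\end{equation}

\begin{lemma}\label{lem:omega}
(i) There is an admissible $\omega$ such that
$$r_1\asymp\Im\omega\asymp N^{\varepsilon_0}\rho,\qquad|z_1-E_0|\lesssim\Im z_1\asymp\kappa_1,\qquad\eta\le\kappa_1\lesssim N^{3\varepsilon_0}\eta .$$
(ii) If $m_2=1$ and $m_3\le-c_0$, there is $c>0$ such that $\omega=\omega_0+x+iN^{-2}$ is admissible for all $x\in[N^{\varepsilon_0}\rho,c]$, with $\Re z_1-E_0\asymp\kappa_1\asymp x^2$.
\end{lemma}

\begin{proof}
For $\zeta=\omega-\omega_0=x+iy$ small, Taylor's formula gives
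$$\mu=m_2+2xm_3+(3x^2-y^2)m_4+O(|\zeta|^3),\qquad z_1-E_0=(1-m_2)\zeta-m_3\zeta^2+O(|\zeta|^3).$$
Note that $m_4\ge m_2^2\ge1/2$. For (i), let $r_*=N^{\varepsilon_0}\rho$ and take $|x|=r_*$ with $xm_3\le0$, and $y=2r_*$. Then
$$1-\mu=2\gamma r_*+m_4r_*^2+O\big(r_*^3+\rho(\gamma+\rho)\big)\asymp r_*(\gamma+r_*).$$
So $r_1\asymp r_*$, and the other claims follow. For (ii), we have $1-\mu=2\gamma x+O(x^2)$ and $\Re z_1-E_0=\gamma x^2+O(x^3)$, with $\gamma\asymp1$.
\end{proof}

\subsection{Propagators and norms}

From now on $\omega$ is admissible. Set $M^+=(A-\omega)^{-1}$, $M^-=(M^+)^*$ and $\mu_{\sigma_1\cdots\sigma_k}=W^{-1}\Tr M^{\sigma_1}\cdots M^{\sigma_k}$. Then
\begin{equation}\label{vertex}
|\mu_{\sigma_1\sigma_2}|\le\mu,\qquad|\mu_{\sigma_1\sigma_2\sigma_3}|\le\gamma+C|\omega-\omega_0|\lesssim\gamma+r_t=\frac{s_t}{r_t},\qquad|\mu_{\sigma_1\cdots\sigma_k}|\lesssim1 .
\end{equation}
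The middle bound is where the cancellation at a cusp enters.

To a pair of signs we attach the symmetric matrix $\Theta_t=(I-t\mu_{\sigma\sigma'}S)^{-1}$. The signs are omitted from the notation. Let $\beta_1=1,\beta_2,\dots,\beta_n$ be the eigenvalues of $S$. Note that
\begin{equation}\label{Ttrace}
T\ge1+\sum_{j\ge2}\frac1{1-\beta_j}\ge\frac n2,\qquad\text{and}\qquad 1-y\beta_j\ge\frac{1-\beta_j}2\quad(0\le y\le1).
\end{equation}
By its Neumann series, $\Theta_t$ is dominated entrywise by $(I-(1-s)S)^{-1}$. The latter matrix is positive definite, so its largest entry is on the diagonal. By \eqref{Ttrace} and the definition of $T$, this entry is at most $1/(ns)+2T/n$. Therefore
\begin{equation}\label{theta}
\max_a\sum_b|\Theta_{ab}|\le\frac1s,\qquad\max_{a,b}|\Theta_{ab}|\le\frac{2V}{ns}.
\end{equation}

For $f\in\C^n$, let $|f|_p$ be the $L^p$ norm for the \emph{uniform probability} on the sites. We measure $f$ at time $t$ in four ways:
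\begin{align*}
\|f\|_t&=\kappa^{-1}\min_{f=f'+f''}\big(|f'|_\infty+V|f''|_1\big),&[f]_t&=\kappa^{-1}V|f|_1,\\
\langle f\rangle_t&=\big([f]_t\,\|f\|_t\big)^{1/2},&\{f\}_t&=r^{-1}V^{1/2}|\Theta_tf|_2 .
\end{align*}
We have $\|f\|\le\langle f\rangle\le[f]\le V\|f\|$. The coordinate vectors satisfy $[e_a]=R$, and the constant vector satisfies $\|\mathbf 1\|\le1/\kappa$.

\begin{lemma}\label{lem:norms}
At any time,
\begin{equation}\label{thetaf}
|\Theta f|_\infty\le2r\|f\|,\qquad V|\Theta f|_1\le r[f],\qquad\{f\}\le2\langle f\rangle,\qquad[f]\le N\{f\}.
\end{equation}
For $u\le t$, the transported vector $f_u=\Theta_u^{-1}\Theta_tf$ satisfies
\begin{equation}\label{transport}
\|f_u\|_u\le3\frac{r_t}{r_u}\|f\|_t,\qquad[f_u]_u\le\frac{r_u}{r_t}[f]_t,\qquad\langle f_u\rangle_u\le2\langle f\rangle_t,\qquad\{f_u\}_u\le\{f\}_t .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds in \eqref{thetaf} follow from \eqref{theta}, and the third from $|g|_2^2\le|g|_1|g|_\infty$. The fourth follows from $|f|_1\le2|\Theta f|_2$ and $2V^{1/2}/s\le N$.

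Next, $f_u=f+(t-u)\mu_{\sigma\sigma'}S\Theta_tf$ and $(t-u)\mu=s_u-s_t$. By \eqref{mono}, $\|f\|_u\le(r_t/r_u)\|f\|_t$. The second summand has sup norm at most $2s_ur_t\|f\|_t$, and dividing by $\kappa_u=s_ur_u$ gives the first bound in \eqref{transport}. For the second, combine $|f_u|_1\le(s_u/s_t)|f|_1$ with $R_u\le(r_t/r_u)R_t$ and $s_u/s_t\le(r_u/r_t)^2$. The third follows from the first two. The last holds by \eqref{mono}, since $\Theta_uf_u=\Theta_tf$.
\end{proof}

\subsection{Loops and their deterministic equivalents}

Let $X_t$ be the Hermitian Brownian motion with $X_0=0$ and $X_1=X$. Set
$$G_t=G_t^+=(I_n\otimes A+X_t-z_t)^{-1},\qquad G_t^-=G_t^* .$$
We identify $f\in\C^n$ with the matrix $\sum_af(a)P_a$. A \emph{loop} of length $k$ is a cyclic word $\ell=(\sigma_1,f_1,\dots,\sigma_k,f_k)$ of signs and deterministic vectors. The vectors are called its \emph{legs}, and the leg $f_i$ carries the pair of signs $(\sigma_i,\sigma_{i+1})$. Writing $G_i=G_t^{\sigma_i}$, we define
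$$\cL_t(\ell)=\Tr\,G_1f_1\cdots G_kf_k .$$
We often list only the legs. By cyclicity, any leg may be called $f_1$.

For $1\le i\le j\le k$, the \emph{cut} $(i,j)$ produces the two loops $\ell'_a$ and $\ell''_b$ that correspond to
$$\Tr\,G_if_i\cdots f_{j-1}G_jP_a\qquad\text{and}\qquad\Tr\,G_jf_j\cdots f_kG_1f_1\cdots f_{i-1}G_iP_b .$$
Their lengths add up to $k+2$; they are $1$ and $k+1$ when $i=j$. For two functions of loops we put
$$(F\star_{ij}F')(\ell)=\frac1W\sum_{a,b}S_{ab}\,F(\ell'_a)\,F'(\ell''_b).$$
Following \cite{YY}, the deterministic equivalent $\cK_t$ is the solution, multilinear in the legs, of
\begin{equation}\label{defK}
\partial_t\cK_t=\sum_{i<j}\cK_t\star_{ij}\cK_t,\qquad\cK_0(\ell)=\cL_0(\ell)=W\mu_{\sigma_1\cdots\sigma_k}\sum_af_1(a)\cdots f_k(a).
\end{equation}
For $k=1$ it is constant in time. For $k=2$ it equals $W\mu_{\sigma_1\sigma_2}f_1^{\mathsf T}\Theta_tf_2$. For $k\ge3$ the equation is linear once shorter loops are known. In particular, by \eqref{thetaf} and \eqref{ident},
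\begin{equation}\label{K2}
|\cK(f_1,f_2)|\le2\,\frac{Wr}R\,[f_1]\,\|f_2\| .
\end{equation}

Given $t$ and $\ell$, let $\ell_u$ be the loop whose legs are the transported vectors $f_{i,u}$. They satisfy
\begin{equation}\label{cancel}
\partial_uf_{i,u}(b)=-\mu_{\sigma_i\sigma_{i+1}}(S\Theta_uf_{i,u})(b)=-\frac1W\sum_aS_{ab}\,\cK_u(f_{i,u},e_a).
\end{equation}
So differentiating the legs cancels exactly those terms of a cut in which $\cK$ is evaluated on a loop of length $2$.

\begin{lemma}\label{lem:tree}
For $k\ge3$ and each choice of signs, there is a kernel $\cV_t$ such that
$$\cK_t(\ell)=\sum_{a_1,\dots,a_k}\cV_t(a_1,\dots,a_k)\prod_i(\Theta_tf_i)(a_i).$$
The sum of $|\cV_t|$ over all its variables but any one is $\prec Ws\,r^{2-k}$. Consequently, if $\sum_i1/p_i=1$,
\begin{equation}\label{holder}
\sum_{a_1,\dots,a_k}|\cV_t(a_1,\dots,a_k)|\prod_i|g_i(a_i)|\prec Ns\,r^{2-k}\prod_i|g_i|_{p_i}.
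\end{equation}
\end{lemma}

\begin{proof}
The first formula defines $\cV_t$, and $\cV_0=W\mu_{\sigma_1\cdots\sigma_k}1_{a_1=\cdots=a_k}$. By \eqref{vertex}, and since $r^2\le s\le1$, the kernel $\cV_0$ obeys the bound claimed at time $t$. By \eqref{defK} and \eqref{cancel}, $\partial_u\cV_u$ is the sum of the kernels
$$\frac1W\sum_{b,b'}\cV'_u(\dots,b)\,(\Theta_uS\Theta_u)_{bb'}\,\cV''_u(\dots,b')$$
over the cuts in which both lengths are at least $3$, and hence less than $k$. There is no such cut if $k=3$. If $k\ge4$, induction and \eqref{theta} bound the marginals of $|\partial_u\cV_u|$ by $Wr_u^{2-k}$, in the sense of $\prec$. By \eqref{mono}, $r_u^{2-k}\le r_t^{2-k}s_t/s_u$. We integrate in $u$ using \eqref{small}. Finally, \eqref{holder} is H\"older's inequality for the measure $|\cV_t|$.
\end{proof}

The next lemma lists the consequences we need. The legs $g_1,\dots,g_l$ may occur in any order in the loop, and $\Pi_j=\prod_{i\ge j}\|g_i\|$.

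\begin{lemma}\label{lem:K}
(i) For $l\ge3$, we have $|\cK(g_1,\dots,g_l)|\prec Nsr^2\min\big(\Pi_1,\ \{g_1\}\{g_2\}\Pi_3\big)$.

(ii) For $l\ge2$, the \emph{merged leg} $h(b)=W^{-1}\sum_aS_{ab}\cK(g_1,\dots,g_l,e_a)$ satisfies
$$s\|h\|\prec\Pi_1,\quad s[h]\prec[g_1]\Pi_2,\quad s\langle h\rangle\prec\langle g_1\rangle\Pi_2,\quad s\{h\}\prec\{g_1\}\Pi_2,\quad s\{h\}\prec\{g_1\}\{g_2\}\Pi_3 .$$

(iii) For $l\ge2$, let $\ell_{ab}$ have the legs $g_1,\dots,g_l,e_a,e_b$ in any fixed order. Then
$$\frac sW\sum_{a,b}S_{ab}|\cK(\ell_{ab})|\prec\{g_1\}\{g_2\}\Pi_3 .$$
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{holder}, \eqref{thetaf} and $V\ge1$. For (ii), duality in \eqref{holder} and the first bound in \eqref{theta} give
$$|h|_p\prec r\prod_i\big(|\Theta g_i|_{p_i}/r\big),\qquad\frac1p=\sum_i\frac1{p_i}\le1 .$$
Taking all $p_i=\infty$ gives the first bound. Changing $p_1$ to $1$ gives the second, and the third is their geometric mean. Since $s\{h\}\le V^{1/2}|h|_2/r$, the choice $p_1=2$ gives the fourth. The choice $p_1=p_2=2$ gives $s[h]\prec\{g_1\}\{g_2\}\Pi_3$, and $\{h\}\le2[h]$ gives the fifth.

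For (iii), let $\Theta,\Theta'$ be the propagators of the legs $e_a,e_b$. By \eqref{theta}, $\sum_{a,b}|\Theta_{a'a}|S_{ab}|\Theta'_{bb'}|\le2V/(ns^2)$ for all $a',b'$. It remains to apply \eqref{holder} with $k=l+2$, with exponent $2$ for $\Theta g_1$ and $\Theta g_2$, and with exponent $\infty$ in the other variables.
\end{proof}

\section{Comparison of the loops with their deterministic equivalents}\label{sec:loops}

\subsection{Two fundamental estimates}

Set $\cD_t=\cL_t-\cK_t$. Both results below are uniform in admissible $\omega$, in $t\in[0,1]$ and in the legs.

\begin{proposition}\label{prop:path}
We have $\|G_t\|_\op\prec1/\kappa_t$ and, for every loop,
$$|\cD_t(\ell)|\prec\langle f_1\rangle_t\prod_{i\ge2}\|f_i\|_t .$$
\end{proposition}

When $f$ is orthogonal to the constants, $\{f\}$ can be much smaller than $\|f\|$. The second estimate captures this gain for two legs, in expectation. A \emph{family} $\cF$ is a finite collection of loops, in which at most two legs altogether are \emph{marked}, and each loop without a marked leg has one \emph{distinguished} leg. Its weight $\mathsf w_t(\cF)$ is the product of $\{f\}_t$ over the marked legs, of $\langle f\rangle_t$ over the distinguished legs, and of $\|f\|_t$ over the others.

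\begin{proposition}\label{prop:mom}
For every family, $\big|\E\prod_{\ell\in\cF}\cD_t(\ell)\big|\prec\mathsf w_t(\cF)$.
\end{proposition}

Since $\|G_t\|_\op\le N^3$ and all our norms are comparable up to powers of $N$, bounds in the sense of $\prec$ are equivalent to bounds on all moments. They may therefore be integrated in time or in expectation. By \eqref{small}, a factor $1/s_u$ is harmless in a time integral. We use these facts without further mention.

\subsection{Some technical lemmas}

For a loop $\ell$, let $Y_i=G_if_i\cdots f_kG_1f_1\cdots f_{i-1}G_i$, which contains $k+1$ resolvents. Define
$$\cQ(\ell)=\frac1W\sum_i\sum_{a,b}S_{ab}\|P_aY_iP_b\|_\HS^2,\qquad\cB=\sum_{i\le j}\cD\star_{ij}\cD .$$
Let $\cA$ be the sum of those terms $\cK\star_{ij}\cD$ and $\cD\star_{ij}\cK$, $i\le j$, in which $\cK$ is evaluated on a loop of length at least $3$. Each term of $\cA(\ell)$ is the value of $\cD$ on a \emph{shorter} loop, obtained by replacing at least two consecutive legs of $\ell$ by their merged leg.

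\begin{lemma}\label{lem:duhamel}
For every loop $\ell$ and time $t$,
\begin{equation}\label{duhamel}
\cD_t(\ell)=\int_0^t(\cA_u+\cB_u)(\ell_u)\,du-\sum_i\int_0^t\Tr\big(Y_i(\ell_u)\,dX_u\big).
\end{equation}
The quadratic variation of the last term is at most $k\int_0^t\cQ_u(\ell_u)\,du$.
\end{lemma}

\begin{proof}
We have $dX\,Y\,dX=\mathcal S[Y]\,dt$, where $\mathcal S[Y]=W^{-1}\sum_{a,b}S_{ab}\Tr(YP_a)P_b$. Since $dz_t=-m(\omega)dt$, It\^o's formula gives
$$dG=-G\,dX\,G+G\big(\mathcal S[G]-m(\omega)\big)G\,dt .$$
For a fixed loop this yields the hierarchy of \cite{YY}:
$$d\cL=\sum_{i<j}\cL\star_{ij}\cL\,dt+\sum_i\cD\star_{ii}\cL\,dt-\sum_i\Tr(Y_i\,dX).$$
Substitute $\cL=\cK+\cD$ and subtract \eqref{defK}. Along $\ell_u$, the terms containing $\cK$ on a loop of length $2$ disappear by \eqref{cancel}. As $\cD_0=0$, we obtain \eqref{duhamel}. The bound on the quadratic variation is the Cauchy--Schwarz inequality.
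\end{proof}

Fix $\varepsilon\in(0,\varepsilon_0/2]$, so that $\Delta_t\le N^{-5\varepsilon}$ for large $N$. Let $\mathsf B_t$ be the set of the $n+1$ vectors $\kappa_t\mathbf 1$ and $e_a/R_t$, and let
$$\Xi_t=\max_{B,B'\in\mathsf B_t}\|B^{1/2}G_tB'^{1/2}\|_\op .$$
We consider the following conditions, for all signs, all sites $a$ and all $B\in\mathsf B_t$:
\begin{equation}\label{good}
\Xi_t\le N^\varepsilon,\qquad|\cD_t(e_a)|\le N^{2\varepsilon}R_t,\qquad|\cD_t(e_a,B)|\le N^{3\varepsilon}R_t .
\end{equation}

\begin{lemma}\label{lem:good}
If \eqref{good} holds, then every loop of length $k$ satisfies, at time $t$,
$$s\,\cQ(\ell)\lesssim N^{2\varepsilon k}\langle f_1\rangle^2\prod_{j\ge2}\|f_j\|^2,\qquad s\,|(\cD\star_{ii}\cL)(\ell)|\lesssim N^{\varepsilon(k+1)}[f_1]\prod_{j\ge2}\|f_j\| .$$
\end{lemma}

\begin{proof}
By definition of the norm, $|f|$ is bounded entrywise by $\|f\|$ times a convex combination of elements of $\mathsf B_t$. It also equals $[f]$ times a convex combination of the vectors $e_a/R$. By \eqref{K2}, \eqref{good} and $Wr/R\ge1/\Delta$, we have $\|P_aG^\pm B^{1/2}\|_\HS^2\lesssim Wr$. Hence, for all vectors $f,f'$,
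\begin{equation}\label{sandwich}
\big\||f|^{1/2}G^\pm|f'|^{1/2}\big\|_\op^2\le N^{2\varepsilon}\|f\|\,\|f'\|,\qquad
\big\||f|^{1/2}G^\pm|f'|^{1/2}\big\|_\HS^2\lesssim\frac{Wr}R[f]\,\|f'\| .
\end{equation}
By taking adjoints, the roles of $f$ and $f'$ in the second bound may be exchanged. In a product of resolvents we factor each leg as $|f|^{1/2}(f/|f|)|f|^{1/2}$ and apply \eqref{sandwich} to each resolvent.

Write $Y_i=Y'f_1Y''$. Since $S$ is stochastic,
$$\sum_{a,b}S_{ab}\|P_aY_iP_b\|_\HS^2\le\big\|Y'|f_1|^{1/2}\big\|_\HS^2\ \max_b\big\||f_1|^{1/2}Y''P_b\big\|_\op^2 .$$
Use the Hilbert--Schmidt bound for the last resolvent of $Y'$, and the operator bound for the other $k$ resolvents. The two ends contribute $\|\mathbf 1\|\le1/\kappa$ and $\|e_b\|\le R$. As $W^{-1}\cdot(Wr/R)\cdot R/\kappa=1/s$, the first claim follows.

Next, $(\cD\star_{ii}\cL)(\ell)$ is a trace of $k+1$ resolvents with one additional (random) leg $h$. By \eqref{good}, $\|h\|\le N^{2\varepsilon}R/(W\kappa)$. Use the Hilbert--Schmidt bound for the two resolvents adjacent to $f_1$, and the operator bound for the other $k-1$. This gives the second claim.
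\end{proof}

\subsection{Proof of Propositions \ref{prop:path} and \ref{prop:mom}}

\begin{proof}[Proof of Proposition \ref{prop:path}]
At time $0$ we have $\cD=0$. Also $\Xi_0\lesssim1$, because $\kappa_0\le1$ and $R_0\ge1/2$ by \eqref{Ttrace}. Let $\tau$ be the first time at which one of the inequalities \eqref{good} is an equality, and $\tau=1$ if there is none. In Steps 1 and 2, all bounds are on the event $\{t\le\tau\}$. We estimate the martingale in \eqref{duhamel}, stopped at $\tau$, by the Burkholder--Davis--Gundy inequality.

\medskip\noindent\emph{Step 1.} We show by induction on $k$ that
\begin{equation}\label{step1}
|\cD_t(\ell)|\prec N^{\varepsilon(k+1)}\,w,\qquad w:=[f_1]_t\prod_{i\ge2}\|f_i\|_t .
\end{equation}
For $k=1$ this follows from \eqref{good} by linearity. Let $k\ge2$. By \eqref{transport}, the growth of $[f_{1,u}]_u$ is compensated by the decay of $\|f_{2,u}\|_u$, so that
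$$[f_{1,u}]_u\prod_{i\ge2}\|f_{i,u}\|_u\lesssim w\qquad(u\le t).$$
Suppose that \eqref{step1} holds for length $k$, at all times, with a deterministic factor $\Lambda$ in place of $N^{\varepsilon(k+1)}$. This is trivially so when $\Lambda$ is a large power of $N$. We bound the contributions to \eqref{duhamel}.
\begin{itemize}
\item The martingale is $\prec N^{\varepsilon k}w$, by Lemma \ref{lem:good}.
\item The terms of $\cA+\cB$ with $i=j$ add up to $\sum_i\cD\star_{ii}\cL$. They contribute $\prec N^{\varepsilon(k+1)}w$, by Lemma \ref{lem:good}.
\item The other terms of $\cA$ contribute $\prec N^{\varepsilon k}w$, by induction and Lemma \ref{lem:K}(ii).
\item In $\cD\star_{ij}\cD$ with $i<j$, we take the new legs $e_a,e_b$ as first legs. The sum over $a,b$ gives the factor $nR_u^2/W=\Delta_u/s_u$. If both lengths are at least $3$, induction gives the contribution $N^{-5\varepsilon}N^{\varepsilon(k+4)}w$. Otherwise the lengths are $2$ and $k$, and the contribution is $\prec N^{-5\varepsilon}N^{3\varepsilon}\Lambda w$. Here the factor of length $2$ is bounded by induction if $k\ge3$. If $k=2$, we use instead $|\cD_u(f_{1,u},e_a)|\le N^{3\varepsilon}R_u[f_{1,u}]_u$, which follows from \eqref{good}.
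\end{itemize}
Thus $\Lambda$ can be replaced by $N^{\varepsilon(k+1)}+N^{-2\varepsilon}\Lambda$. Finitely many iterations give \eqref{step1}.

\medskip\noindent\emph{Step 2.} We show that
\begin{equation}\label{step2}
|\cD_t(\ell)|\prec N^{\varepsilon k}\langle f_1\rangle_t\prod_{i\ge2}\|f_i\|_t,\qquad|\cD_t(\ell)|\prec\big(N+N^{\varepsilon(k-1)}\big)\prod_{i\ge1}\|f_i\|_t .
\end{equation}
Now \eqref{step1} is known for all lengths. Applying it with the new legs as first legs, also when $i=j$, we get
$$s\,|\cB(\ell)|\prec\Delta N^{\varepsilon(k+4)}\prod_i\|f_i\|\le N^{\varepsilon(k-1)}\prod_i\|f_i\| .$$
Moreover, $\|P_aY_iP_b\|_\HS^2$ is the value of $\cL$ on a loop of length $2k+2$. By Lemma \ref{lem:K}(i) and \eqref{step1},
\begin{equation}\label{Q2}
s\,\cQ(\ell)\prec\Delta\big(N+N^{\varepsilon(2k+3)}\big)\prod_i\|f_i\|^2\le\big(N+N^{2\varepsilon(k-1)}\big)\prod_i\|f_i\|^2 .
\end{equation}
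Both bounds in \eqref{step2} now follow from \eqref{duhamel} and \eqref{transport}, by induction on $k$. The terms of $\cA$, which are absent for $k=1$, are handled by Lemma \ref{lem:K}(ii). The martingale is handled by Lemma \ref{lem:good} for the first bound, and by \eqref{Q2} for the second.

\medskip\noindent\emph{Step 3.} Take an even $k\ge4$ with $\varepsilon(k-1)\ge1$. The operator norm is at most the Schatten norm, so
$$\Xi_t^k\le\max_{B,B'\in\mathsf B_t}\Tr\,(G_tB'G_t^*B)^{k/2}\prec N^{\varepsilon(k-1)}$$
on $\{t\le\tau\}$, by Lemma \ref{lem:K}(i) and the second bound in \eqref{step2}. The first bound in \eqref{step2} gives $|\cD_t(e_a)|\prec N^\varepsilon R_t$ and $|\cD_t(e_a,B)|\prec N^{2\varepsilon}R_t$. So each inequality in \eqref{good} is improved by a power of $N$.

With high probability, this improvement holds simultaneously at all times $t\le\tau$ of a grid of mesh $N^{-100}$. Since $\|G_t\|_\op\le N^3$, with high probability the quantities $\Xi_t$, $\cD_t(e_a)/R_t$ and $\cD_t(e_a,B)/R_t$ vary by at most $1$ between consecutive grid times. Hence $\tau=1$ with high probability. As $\varepsilon$ is arbitrarily small and $\kappa_t\|G_t\|_\op\le\Xi_t$, the proposition follows from \eqref{good} and \eqref{step2}.
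\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
Write $\cD_t(\cF)$ for the product. For the empty family, both $\cD_t(\cF)$ and the weight are $1$. We prove that for every integer $q\ge0$ and every family,
\begin{equation}\label{indq}
|\E\,\cD_t(\cF)|\prec\big(1+N^{2-q\varepsilon_0}\big)\,\mathsf w_t(\cF).
\end{equation}
For $q=0$ this follows from Proposition \ref{prop:path}, because each of the at most two marked legs satisfies $\|f\|\le\langle f\rangle\le N\{f\}$. Assume \eqref{indq} for $q-1$ and all families. We prove it for $q$ by induction on the total number of legs.

Let $\cF$ be nonempty and let $\cF_u$ be the transported family. Then $\cD_0(\cF_0)=0$, and $\mathsf w_u(\cF_u)\lesssim\mathsf w_t(\cF)$ by \eqref{transport}. By Lemma \ref{lem:duhamel} and It\^o's formula, $\partial_u\E\,\cD_u(\cF_u)$ is a sum of expectations of two forms. Either one factor is replaced by $\cA+\cB$, or two factors are replaced by their covariation
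$$\frac1W\sum_{i,i'}\sum_{a,b}S_{ab}\Tr\big(Y_iP_aY'_{i'}P_b\big).$$
The last trace is the value of $\cL=\cK+\cD$ on a joined loop, which carries the legs of both loops together with $e_a,e_b$. This gives three kinds of terms.
\begin{itemize}
\item A term of $\cA$ gives a family with fewer legs. We declare the merged leg marked, or distinguished, if one of the legs it replaces was so. By Lemma \ref{lem:K}(ii), the new weight is $\prec\mathsf w_u(\cF_u)/s_u$.
\item The part $\cK$ of a covariation is deterministic. We apply Lemma \ref{lem:K}(iii). If the two loops contain two marked legs, these are $g_1,g_2$. Otherwise $g_1,g_2$ are the marked or distinguished legs of the two loops. Since $\|f\|+\{f\}\lesssim\langle f\rangle$, the result is $\prec1/s_u$ times the weight of these two loops. It multiplies the expectation of a family with fewer legs.
\item A term of $\cB$, or the part $\cD$ of a covariation, gives families with two more legs $e_a,e_b$. In each new loop without a marked leg, we distinguish a new leg. The formerly distinguished legs of the modified loops become ordinary. The weight is multiplied by at most $R_u^2$, and the sum over $a,b$ gives the factor $\Delta_u/s_u\le N^{-\varepsilon_0}/s_u$.
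\end{itemize}
We use the induction on the number of legs for the first two kinds, and \eqref{indq} with $q-1$ for the third. Integration in $u$ gives \eqref{indq}. It remains to take $q\ge2/\varepsilon_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:P}, \ref{thm:A} and \ref{thm:U}}\label{sec:proofs}

Unless otherwise stated, $\omega$ is given by Lemma \ref{lem:omega}(i), $t=1$ and $z=z_1$. We write $G(w)=(H-w)^{-1}$ and $G=G(z)$. The notation $a\lessapprox b$ means that $a\le N^{C\varepsilon_0}b$ for large $N$, with $C$ independent of $\varepsilon_0$. Thus $V\asymp1$, $Nsr^2\lessapprox1$ and $\eta\le\kappa\lessapprox\eta$.

We treat slightly more general observables $F(H)=\Phi(\Tr\varphi(H))$. The real function $\varphi$ may depend on $N$, and satisfies
\begin{equation}\label{testf}
\operatorname{supp}\varphi\subset\{x:|x-E_0|\le N^{3\varepsilon_0}\eta\},\qquad|\varphi^{(j)}|\le C_j\eta^{-j}\quad(j\ge0).
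\end{equation}
Let $\vartheta=\pi^{-1}\bar\partial\tilde\varphi$, where $\tilde\varphi$ is an almost analytic extension of $\varphi'$ supported in $\operatorname{supp}\varphi+i[-\eta,\eta]$. It can be chosen so that $|\vartheta(w)|\lesssim\eta^{-2}|\Im w/\eta|^{10}$, and $\int\vartheta\,d^2w=0$. The Helffer--Sj\"ostrand formula $\varphi'(H)=\int\vartheta(w)G(w)\,d^2w$ gives, for the derivatives in a Hermitian direction $Y$,
\begin{equation}\label{HS}
\partial_Y^k\Tr\varphi(H)=(-1)^{k-1}(k-1)!\int\vartheta(w)\Tr\big(G(w)Y\big)^k\,d^2w\qquad(k\ge1).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

For $\theta\in[0,1]$, let $H_\theta$ be the model with profile $(1-\theta)S+\theta J$. By \eqref{Ttrace}, its hitting time parameter is at most $2T$. So Sections \ref{sec:det} and \ref{sec:loops} apply to $H_\theta$, uniformly in $\theta$.

Let $\psi_2,\dots,\psi_n$ be real orthogonal eigenvectors of $S$ for $\beta_2,\dots,\beta_n$, with $|\psi_j|_2=1$. They are orthogonal to $\mathbf 1$, and $(S-J)/W=N^{-1}\sum_{j\ge2}\beta_j\psi_j\psi_j^{\mathsf T}$. Gaussian integration by parts and \eqref{HS} give
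\begin{equation}\label{interp}
\frac d{d\theta}\E F(H_\theta)=-\frac1{2N}\sum_{j\ge2}\beta_j\,\E\Big[\Phi''\,\Tr\big(\psi_j\varphi'(H_\theta)\big)^2-\Phi'\int\vartheta(w)\big(\Tr\psi_jG(w)\big)^2d^2w\Big],
\end{equation}
where $\Phi'$ and $\Phi''$ are evaluated at $\Tr\varphi(H_\theta)$.

We have $|\mu_{\sigma\sigma'}|\le1$ and $\mu_{\sigma\sigma'}=1+o(1)$. Hence $|1-\mu_{\sigma\sigma'}x|\ge(1-x)/2$ for $x\in[-1,1]$, and for all signs
$$\{\psi_j\}\lesssim Q_j:=\frac1{\rho\,\big(1-(1-\theta)\beta_j\big)}.$$
The trace $\Tr\psi_jG^k$ is a loop with legs $\psi_j,\mathbf 1,\dots,\mathbf 1$. Its part $\cK$ vanishes for $k=1,2$. For $k=3$ we bound this part by Lemma \ref{lem:K}(i), using $\{\mathbf 1\}\lesssim1/\kappa$. Likewise, $\|G\psi_jG\|_\HS^2$ is a loop with legs $\psi_j,\mathbf 1,\psi_j,\mathbf 1$. Lemma \ref{lem:K}(i) and Proposition \ref{prop:mom}, with the two legs $\psi_j$ marked, give
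\begin{equation}\label{traceless}
\E|\Tr\psi_jG^k|^2\lessapprox Q_j^2\,\eta^{2-2k}\quad(k=1,2,3),\qquad\E\|G\psi_jG\|_\HS^2\lessapprox Q_j^2\,\eta^{-2}.
\end{equation}
By \eqref{K2} and Proposition \ref{prop:path}, $\|G\|_\HS\lessapprox1/\eta$ with high probability. Since $|x-z|\lessapprox\eta$ on the support of $\varphi$, on this event $|\Tr\varphi(H_\theta)|\lessapprox1$, and so $|\Phi'|+|\Phi''|\lessapprox1$. The complementary event is negligible in \eqref{interp}, where all terms are bounded by a power of $N$.

In an eigenbasis of $H_\theta$ one sees that $|\Tr(\psi_j\varphi'(H_\theta))^2|\lessapprox\eta^2\|G\psi_jG\|_\HS^2$. For the second term of \eqref{interp}, we write
$$G(w)=\sum_{k=1}^3(w-z)^{k-1}G^k+(w-z)^3G^3G(w),\qquad|\Tr\psi_jG^3G(w)|\le\frac{\|G\psi_jG\|_\HS\,\|G\|_\HS}{|\Im w|}.$$
By \eqref{traceless}, the modulus of the $j$-th expectation in \eqref{interp} is therefore $\lessapprox Q_j^2$. Finally, by \eqref{Ttrace},
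$$\frac1N\sum_{j\ge2}\int_0^1Q_j^2\,d\theta=\frac1{N\rho^2}\sum_{j\ge2}\frac1{1-\beta_j}\le\frac T{N\rho^2}.$$
We have proved that, for every $\varphi$ satisfying \eqref{testf},
\begin{equation}\label{general}
\big|\E F(H)-\E F(H^{\GUE})\big|\lessapprox\frac T{N\rho^2}.
\end{equation}
This implies \eqref{main1}, since $\varepsilon_0$ is arbitrarily small.

For \eqref{main2}, take $\theta=0$. Parseval's identity gives
$$\frac1n\sum_a\big(n\|P_au_i\|^2-1\big)^2=\sum_{j\ge2}|u_i^*\psi_ju_i|^2 .$$
The sum of $|u_i^*\psi_ju_i|^2$ over the indices with $|\lambda_i-E_0|\le C\eta$ is $\lessapprox\eta^4\|G\psi_jG\|_\HS^2$. By \eqref{traceless} and \eqref{Ttrace}, the left side of \eqref{main2} is thus $\lessapprox\eta^2\sum_jQ_j^2\le\eta^2T^2/\rho^2$. This is the claimed bound. \qed

\subsection{Proof of Theorems \ref{thm:P} and \ref{thm:A}}

We need the asymptotics of the deformed GUE. They go back to \cite{BH,TW2,Shc,CP}. We quote a special case of the main theorem of \cite{NV}, which requires no convergence of $\nu$.

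\begin{proposition}[\cite{NV}]\label{prop:GUE}
Assume $(H_2)$ with $m_2=1$. The following holds for the correlation kernel of $H^{\GUE}$, after a suitable conjugation.
\begin{itemize}
\item[(i)] If $m_3=0$, the kernel of the points $m_4^{-1/4}N^{3/4}(\lambda_i-E_0)$ converges locally uniformly to $K_P$.
\item[(ii)] If $m_3\le-c_0$, there is $\varepsilon'>0$ such that the kernel of the points $\gamma^{-1/3}N^{2/3}(\lambda_i-E_0)$ equals the Airy kernel plus $o(e^{-x-y})$, uniformly for $x,y\in[-C,N^{\varepsilon'}]$, for every fixed $C$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:P}]
(i) Here $\rho=N^{-1/4}$ and $m_4\asymp1$. Both claims hold for $H^{\GUE}$ by Proposition \ref{prop:GUE}(i). Convergence in law passes to $H$ by \eqref{general} with $\Phi(x)=e^{ix}$. With $\Phi(x)=x^k$ and polarization, \eqref{general} also shows that the expectations $\E\prod_{j=1}^k\sum_i\phi_j(x_i)$ have the same limits for both matrices, for all $\phi_j\in C_c^\infty(\R)$. By inclusion and exclusion, the same is true of the sums over distinct indices. Products of test functions determine vague convergence of positive measures on $\R^k$, and the second claim follows.

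(ii) Let $b=\min_aS_{aa}$. The covariance matrix of the diagonal of $X$ is at least $(b/W)I_N$, which dominates the matrix with all entries $b/(WN)$. Hence $X$ has the law of $X'+\xi I_N$, where $\xi$ is a centered Gaussian variable of variance $b/(WN)$, independent of $X'$. The variance of $N^{3/4}\xi$ is $bnN^{-1/2}$, which tends to infinity. The total variation distance between the law of $\sum_i\delta_{x_i}$ and that of any fixed translate therefore tends to $0$, whatever the centering. So every limit point is translation invariant. The Pearcey process is not, since its density grows like $|x|^{1/3}$ \cite{BH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Here $\rho^2\asymp\eta\asymp N^{-2/3}$. Apply Proposition \ref{prop:path} to the points $\omega$ of Lemma \ref{lem:omega}(ii). It gives $\|G(z_1)\|_\op\prec x^{-2}\lesssim N^{2/3}$, while $\Im z_1\le N^{-2}$. So with high probability no eigenvalue lies within $N^{-1}$ of $\Re z_1$. Now $\Re z_1-E_0\asymp x^2$ is continuous in $x$. A union bound over $O(N)$ values of $x$ shows that, for some $c>0$, with high probability
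\begin{equation}\label{gap}
H\ \text{ has no eigenvalue in }\ \big[E_0+\tfrac12N^{3\varepsilon_0}\eta,\ E_0+c\big].
\end{equation}

Let $\phi$ be a smooth function that vanishes near $-\infty$ and is constant near $+\infty$. Choose $\varphi$ satisfying \eqref{testf} and equal to $\phi(\gamma^{-1/3}N^{2/3}(x-E_0))$ for $x\le E_0+\frac12N^{3\varepsilon_0}\eta$. If $\varepsilon_0$ is small, Proposition \ref{prop:GUE}(ii) shows that $\Tr\varphi(H^{\GUE})$ converges in law to the sum of $\phi$ over the points of the Airy process. By \eqref{general} and \eqref{gap}, so does
$$\sum_j\phi\big(\gamma^{-1/3}N^{2/3}(\lambda_{(j)}-E_0)\big).$$
These functions $\phi$ form a vector space, so the convergence holds jointly for finitely many of them. The Airy process has no fixed atoms. Approximating indicators of half-lines from above and below, we obtain the joint convergence of the numbers of points in finitely many half-lines $(y,\infty)$. These numbers determine the distribution function of the $k$ largest points.
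\end{proof}

\subsection{Proof of Theorem \ref{thm:U}}

Write $M=I_n\otimes M^+$. By \eqref{Ttrace} and $(H_3)$,
\begin{equation}\label{Wrho}
W\rho^2\ge N^\delta/2 .
\end{equation}
We first bound the entries of the Gaussian resolvent by the usual Schur complement argument (compare \cite{EKYY} and \cite[Section 4]{YY}).

\begin{lemma}\label{lem:entries}
We have $\max_{x,y}|(G-M)_{xy}|\prec\rho$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:path}, \eqref{K2} and \eqref{mono}, for all $t\in[0,1]$,
\begin{equation}\label{inputs}
\frac{|\Tr P_a(G_t-M)|}W\prec\frac{R_1}W\lesssim\rho,\qquad\frac{\|P_aG_tP_b\|_\HS^2}{W^2}\prec\frac{r_1R_1}W\lesssim\rho^2 .
\end{equation}
Suppose first that $A$ is diagonal, so that $|M_{xx}|\asymp1$. Let $\Lambda_t=\max_{x,y}|(G_t-M)_{xy}|$. We work at time $t$, on the event $\Lambda_t\le N^{-1/8}$. Denote by $G^{(x)}$ and $G^{(xy)}$ the resolvents of the minors. Since $G^{(x)}_{ij}=G_{ij}-G_{ix}G_{xj}/G_{xx}$, their entries differ from those of $G_t$ by $O(\Lambda_t^2)$. For $x\ne y$,
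\begin{align*}
\frac1{G_{xx}}&=\frac1{M_{xx}}+t\,m(\omega)+X_{xx}-\sum_{i,j\ne x}X_{xi}G^{(x)}_{ij}X_{jx},\\
G_{xy}&=-G_{xx}G^{(x)}_{yy}\Big(X_{xy}-\sum_{i,j\ne x,y}X_{xi}G^{(xy)}_{ij}X_{jy}\Big).
\end{align*}
Given the minor, each sum is a quadratic form in Gaussian variables. So it differs from its conditional mean by an amount $\prec$ its conditional standard deviation. By \eqref{inputs}, these standard deviations are $\prec\rho+\Lambda_t^2$. The first mean is $t\,m(\omega)$ up to the same error, and the second is $0$. Also $|X_{xy}|\prec\rho$ by \eqref{Wrho}. Hence $\Lambda_t\prec\rho+\Lambda_t^2$, and so $\Lambda_t\prec\rho$, on our event. As $\Lambda_0=0$ and $\rho\le N^{-1/4}$, continuity in $t$ along a fine grid gives $\Lambda_1\prec\rho$.

The law of $X$ is invariant under conjugation by block diagonal unitary matrices. For general $A$, it is thus enough to bound $u^*(G-M)u'$ for diagonal $A$ and deterministic unit vectors $u,u'$. The diagonal entries contribute at most $\Lambda_1$. The law of $G$ is unchanged under conjugation by a diagonal matrix of independent random signs. The other entries therefore contribute a quadratic form in these signs, with conditional standard deviation at most $2\Lambda_1$. By Khintchine's inequality for quadratic forms, it is $\prec\Lambda_1$.
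\end{proof}

We now exchange the entries. We use moment matching with a smooth cutoff, as in \cite{TV}, along the Bernoulli interpolation of \cite{KY}. Let $p=\lceil10/\varepsilon_0\rceil$. For an arbitrary Hermitian matrix $H$, define
$$g=\frac{G(z)-M}{N^{\varepsilon_0}\rho},\qquad Z=\sum_{x,y}|g_{xy}|^{2p},\qquad\widehat F=\chi(Z)\,F,$$
where $\chi:[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. For the Gaussian matrix, $\chi(Z)=1$ with high probability by Lemma \ref{lem:entries}. It suffices to show that
\begin{equation}\label{goal}
\big|\E\widehat F(\widetilde H)-\E\widehat F(H)\big|\lessapprox N^{-\delta}.
\end{equation}
Indeed, for small $\varepsilon_0$ the case $\Phi=1$ shows that the cutoff can be removed for $\widetilde H$ too, and Theorem \ref{thm:main} then concludes the proof.

\paragraph{Derivatives of $\widehat F$.}Let $l=4$ if three moments match, and $l=5$ if four do. Let $\partial$ be the derivative in a Hermitian direction $Y$ supported on $\{(i,j),(j,i)\}$, with entries of modulus at most $1$. We may assume that $Z\le1$. Then
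$$|G_{xy}|\le U_{xy}:=|M_{xy}|+|M_{yx}|+N^{\varepsilon_0}\rho\lesssim1,\qquad\sum_yU_{xy}^2\lessapprox N\rho^2,\qquad\sum_yU_{xy}^4\lessapprox1,$$
where we used $N\rho^4\le1\le N\rho^2$. Since $\|\Im M\|_\op\lesssim\Im\omega$, we also have $(GG^*)_{xx}=\Im G_{xx}/\Im z\lessapprox\rho/\eta$. The identity
$$G(w)=G+(w-z)\,G\,\big[(H-\bar z)G(w)\big]\,G^*$$
now gives $|(G(w)-M)_{xy}|\lessapprox\rho\,\eta/|\Im w|$ on the support of $\vartheta$. As $\int\vartheta\,d^2w=0$, we may subtract $\Tr(MY)^k$ from the trace in \eqref{HS}. Thus
$$|\partial^k\Tr\varphi(H)|\lessapprox\rho\qquad(1\le k\le l).$$
Next, $|\partial g_{xy}|\lesssim\hat\alpha_{xy}$ and $|\partial^kg_{xy}|\lesssim\alpha_{xy}$ for $1\le k\le l$, where
$$\hat\alpha_{xy}=\frac{U_{xi}U_{jy}+U_{xj}U_{iy}}\rho\ \le\ \alpha_{xy}=\frac{(U_{xi}+U_{xj})(U_{iy}+U_{jy})}\rho\ \lesssim\ \frac1\rho .$$
Consider a product of derivatives of entries of $g$ or $\bar g$, of total order at most $l$. We claim that it is at most a constant times the sum, over the entries involved, of
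$$\Omega^{ij}_{xy}=\alpha_{xy}+\rho^{4-l}\big(\alpha_{xy}^2+\hat\alpha_{xy}^4\big).$$
This is clear for one or two factors. With at least three factors and order at most $4$, at most one factor is not a first derivative, and Young's inequality applies. With at least three factors and order $5$, we first bound one factor by $C/\rho$.

Put $\varpi_{xy}=|g_{xy}|^{2p-5}$. By H\"older's inequality, $\sum_{x,y}\varpi_{xy}\lesssim N^{5/p}\le N^{\varepsilon_0}$ whenever $Z\lesssim1$. The chain rule therefore yields
\begin{equation}\label{derF}
|\partial^l\widehat F|\lessapprox1_{Z\le1}\Big(\rho+\sum_{x,y}\varpi_{xy}\,\Omega^{ij}_{xy}\Big).
\end{equation}
Since $v_{ij}\le1/W$ and $\sum_jv_{ij}=1$, the bounds on $U$ give, for all $x,y$,
$$\sum_{i,j}v_{ij}^2(\rho+\alpha_{xy})\lessapprox n\rho,\qquad\sum_{i,j}v_{ij}^2\,\alpha_{xy}^2\lessapprox\frac1{W\rho^2},\qquad\sum_{i,j}v_{ij}^2\,\hat\alpha_{xy}^4\lessapprox\frac1{(W\rho^2)^2}.$$
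If $l=4$, then $n\rho\le N^{-\delta}$ by assumption. If $l=5$, there is an extra factor $v_{ij}^{1/2}\le\rho$, and $n\rho^2\le1/(W\rho^2)$. In both cases, by \eqref{Wrho},
\begin{equation}\label{sumOmega}
\max_{x,y}\sum_{i,j}v_{ij}^{l/2}\big(\rho+\Omega^{ij}_{xy}\big)\lessapprox N^{-\delta}.
\end{equation}

\paragraph{Interpolation.}Let $H^\theta$ be the Hermitian matrix whose entries on and above the diagonal are chosen independently from $\widetilde H$ with probability $\theta$, and from $H$ otherwise. The derivative of $\E\widehat F(H^\theta)$ is the sum over $i\le j$ of the change in expectation caused by switching the law of the entry $(i,j)$. Expand in the random part of this entry by Taylor's formula. The terms of order less than $l$ cancel, and all these random parts are $\prec W^{-1/2}$. Since the derivatives of $\widehat F$ are bounded by powers of $N$, we obtain
$$\Big|\frac d{d\theta}\E\widehat F(H^\theta)\Big|\lesssim\sum_{i\le j}v_{ij}^{l/2}\ \E\sup_{H',Y}|\partial^l\widehat F(H')|+N^{-10}.$$
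Here $H'$ differs from $H^\theta$ only in the entries $(i,j)$ and $(j,i)$, by at most $N^{\varepsilon_0}W^{-1/2}$.

If $Z(H')\le1$, the entries of its resolvent are bounded. A resolvent expansion then gives
$$|g_{xy}(H')-g_{xy}(H^\theta)|\lesssim(W\rho^2)^{-1/2}\lesssim N^{-\delta/2}.$$
As $p\delta\ge100$, it follows that $Z(H^\theta)\lesssim1$ and $\varpi_{xy}(H')\lesssim\varpi_{xy}(H^\theta)+N^{-2}$. These last weights do not depend on $(i,j)$, and their sum is $\lessapprox1$. By \eqref{derF} and \eqref{sumOmega}, the modulus of the derivative is $\lessapprox N^{-\delta}$. This proves \eqref{goal}, and with it Theorem \ref{thm:U}. \qed

\end{document}
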